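\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{localthm}{Theorem \ref{local}}
\newtheorem*{globalthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}

\title{On finite orbits of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any smooth projective family of complex varieties, the finite monodromy orbits of semisimple local systems have size bounded in terms of the family, the rank, and the degree of the trace field. No integrality is assumed. This applies in every rank to the mapping class groups of closed surfaces.
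\end{abstract}

\maketitle

\section{Introduction}
\subsection{\unskip}
Our subject is a nonabelian form of uniform boundedness for torsion. Let $f:X\to S$ be a smooth projective morphism with connected fibers between smooth connected quasi-projective complex varieties. The group $\Gamma=\pi_1(S,s)$ acts on $\pi=\pi_1(X_s)$ by outer automorphisms, and hence on the isomorphism classes of semisimple representations of $\pi$. In rank one, the characters of finite order have finite orbits. These orbits can be large, but only when the values of the character generate a field of large degree. We show that the same phenomenon governs all finite orbits in all ranks. Here is the case of surfaces.

\begin{theorem}\label{mcg}
Fix $g\geq2$ and $r,D\geq1$. There is a constant $C(g,r,D)$ with the following property. If a semisimple representation of the fundamental group of a closed oriented surface of genus $g$ into $\GL_r(\C)$ has a finite mapping class group orbit, and its traces lie in a number field of degree at most $D$, then the orbit has at most $C(g,r,D)$ elements.
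\end{theorem}

For $r=2$, and for $r<\sqrt{g+1}$, this follows from the descriptions of the finite orbits due to Biswas--Gupta--Mj--Whang \cite{bgmw} and Landesman--Litt \cite{ll}. No classification is known in general; see \cite{litt} for a survey. Theorem \ref{mcg} is an instance of the next result.

\begin{theorem}\label{main}
Fix $f$ and $r,D\geq1$. There is a constant $C(f,r,D)$ such that, for every semisimple $\rho:\pi\to\GL_r(\C)$ with finite $\Gamma$-orbit and with traces in a number field of degree at most $D$, we have
$$|\Gamma\cdot\rho|\leq C(f,r,D).$$
\end{theorem}

Thus one subgroup of finite index in $\Gamma$ fixes all of these representations at once. The closest earlier result that we know is a theorem of Whang \cite{whang}. It bounds the finite orbits of points with coordinates in a fixed finitely generated ring, by reducing modulo two primes in the manner of Minkowski and Bass--Lubotzky \cite{bl}. That bound depends on the primes which are inverted, and so it gives nothing uniform over a number field. Denominators do occur: if $X$ maps to a fixed curve $Y$, every representation of $\pi_1(Y)$ pulls back to a fixed point. In rank two, the factorization theorem of Corlette--Simpson \cite{cs} controls the nonintegral representations. In higher rank they need not come from curves, and Theorem \ref{main} appears to be new.

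We keep the two-prime argument, but run it at primes where $\rho$ need not be integral. What this requires is the following local statement.

\begin{theorem}\label{local}
Fix $f$, $r\geq1$, and a finite extension $F$ of $\Q_p$. There is an integer $N(f,r,F)\geq1$ with the following property. If $\rho:\pi\to\GL_r(\bar\Q_p)$ is semisimple, has traces in $F$, and has finite $\Gamma$-orbit, then every $\gamma\in\Gamma$ satisfies $\gamma^{Np^e}\rho\simeq\rho$ for some $e\geq0$.
\end{theorem}

In place of an invariant lattice we use a pluriharmonic norm, in the sense of Gromov--Schoen \cite{gs}. The reduction of $\rho$ then lives on a spectral curve. The idea of describing local systems in this way is found in \cite{gmn,knps,kuwagaki}. We prove that the spectral curve has a bounded orbit, that it supports boundedly many reductions, and that the depth of a congruence between two local systems does not vary with the fiber. The last fact lets us adapt the classical argument for periodic points in a residue disc, as in \cite{ms,fakhruddin}. Our constants are not effective, and we use the compactness of the fibers throughout.

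\begin{question}
Does Theorem \ref{mcg} hold for surfaces with punctures?
\end{question}

\section{Proofs of the main results}

Section \ref{s:norms} collects facts about pluriharmonic norms. Sections \ref{s:spectral}, \ref{s:depth}, and \ref{s:count} treat spectral curves, depths of congruences, and the number of reductions, respectively. Theorem \ref{local} is proved in Section \ref{s:local}, and Theorems \ref{main} and \ref{mcg} in Section \ref{s:global}.

\subsection{Pluriharmonic norms}\label{s:norms}
Let $F$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field of order $q$. We write ultrametric norms on $F$-vector spaces additively, so that $\nu(v+w)\leq\max(\nu(v),\nu(w))$ and $\nu(\varpi v)=\nu(v)-1$. Put $V_{<t}=\{\nu<t\}$ and $\gr_tV=V_{\leq t}/V_{<t}$. The \emph{type} of $\nu$ is the multiset in $\R/\Z$ of its values on an orthogonal basis. It determines $V$ up to isometry. Spaces of homomorphisms carry the operator norm.

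A \emph{norm} on an $F$-local system $V$ over a K\"ahler manifold $Y$ is a locally Lipschitz family of norms $\nu_y$ on the stalks. Locally this is a map to the Bruhat--Tits building of $\GL_r(F)$. It defines subsheaves $V_{<t}\subset V$.

\begin{definition}
A norm is \emph{split} near $y$ if there is a flat basis $(e_j)$ which is orthogonal at all nearby points, and for which the \emph{exponents} $\nu(e_j)$ are pluriharmonic functions. A norm is \emph{pluriharmonic} if it is locally energy minimizing and is split outside a closed set of Hausdorff codimension at least two.
\end{definition}

On a Riemann surface the second condition follows from the first \cite{gs}. The symmetric functions of the holomorphic forms $2\partial\nu(e_j)$ extend across the exceptional set. They define the \emph{spectral variety} $\Sigma\subset T^*Y$, which is finite over $Y$.

\begin{proposition}\label{exist}
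Let $Y$ be smooth and quasi-projective. Suppose that $\mu_r\subset F$, that $G\subset\SL_r$ is connected and semisimple, and that $V$ has monodromy in $\mu_r\cdot G(F)$, Zariski dense modulo scalars. Then $V$ has a pluriharmonic norm whose spectral variety is algebraic, and for which the trivializing section of $\det V$ has norm $0$.
\end{proposition}

\begin{proof}
By Brotbek--Daskalopoulos--Deng--Mese \cite{bddm}, a Zariski dense representation of $\pi_1(Y)$ into a semisimple group over $F$ admits an equivariant pluriharmonic map to the building, and the invariant polynomials in its differential are logarithmic symmetric differentials. Apply this to the adjoint group of $G$. Then compose with an equivariant embedding into the building of $\SL_r(F)$ that maps apartments affinely into apartments \cite{landvogt}.
\end{proof}

\begin{lemma}\label{cluster}
Let $V$ have a pluriharmonic norm, and let $x\in Y$. Near $x$ there is an orthogonal decomposition $V=\bigoplus_{\alpha\in\Sigma_x}V_\alpha$ into pluriharmonic summands such that, in local coordinates,
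\begin{equation}\label{slope}
\nu_{y'}(v)-\nu_y(v)=\re\alpha(y'-y)+o(|y'-y|)\qquad(y,y'\to x)
\end{equation}
uniformly for nonzero $v\in V_\alpha$.
\end{lemma}

\begin{proof}
Normalize the determinant, to get a harmonic map to the building of $\SL_r(F)$. If it has order one at $x$, then by \cite[Theorems 5.1 and 6.3]{gs} (see also \cite{bdm}) a neighborhood of $x$ is mapped into the union of those apartments of the tangent cone which contain a fixed line. The line gives a nontrivial decomposition of $\bigoplus_{t\in\R/\Z}\gr_tV_x$. Lifting it, we get a decomposition of $V$ that is orthogonal at all nearby points. The summands are pluriharmonic, being the components of a minimizing map into a convex product.

By induction on the rank, we reach summands whose normalized map is constant or has order greater than one at $x$. The mean energy density of such a map on small balls about $x$ tends to zero. So the spectral variety of the summand has a single point over $x$. Group the summands according to this point. Then \eqref{slope} holds along segments that miss the exceptional set, and hence along all segments by continuity.
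\end{proof}

If $V,V'$ are pluriharmonic, then $\Hom(V_\alpha,V'_{\alpha'})$ satisfies \eqref{slope} with $\alpha'-\alpha$. In particular, a local section of it with $\nu\leq0$ near $x$ has $\nu_x<0$ unless $\alpha=\alpha'$. It follows that the induced decomposition of $\gr_tV_x$ is canonical.

Now let $X_s\subset Y$ be a smooth compact curve. Restricting covectors, we obtain \emph{spectral curves} in $T^*X_s$, with multiplicities. The decompositions above restrict to $X_s$ once summands with the same restricted covector are grouped together. Let $Z\subset X_s$ be the finite set over which distinct sheets of the spectral curves of $V$ and $V'$ meet. By \eqref{slope}, the restrictions of $V$, $V'$, and $W=\Hom(V,V')$ are split on $X_s\setminus Z$. Each exponent of $W$ there is constant or has no critical point. For a flat local section $w$, the continuous function $\nu(w)$ is locally a maximum of harmonic functions off $Z$, and so it is subharmonic.

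\begin{lemma}\label{maximum}
The following hold on $X_s$.
\begin{enumerate}
\item A nonzero global section of $W/W_{<t}$ has constant norm. In particular it is nonzero in every stalk.
\item A nonzero homomorphism of sheaves $W_{<t}/W_{<t-1}\to\Q/\Z$ is nonzero on every stalk.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a section $\phi$, the function $\max(\nu(\phi),t)$ is well defined and subharmonic, hence constant. If the constant is $t$, the strong maximum principle shows that $\{\nu(\phi)=t\}$ is open and closed.

(2) For a homomorphism $\psi$, put $\mu(x)=\min(t,\inf\{\nu_x(w):\psi_x(w)\neq0\})$. Off $Z$, the sublevel sets of each exponent are locally connected, so $\mu$ is locally a minimum of finitely many harmonic functions. Being bounded, $\mu$ is constant on $X_s\setminus Z$. If $\psi_x=0$, then $\mu(y)\to t$ as $y\to x$. So $\psi$ vanishes off $Z$, and therefore everywhere.
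\end{proof}

Following Tamarkin \cite{tamarkin}, we treat $t$ as an extra variable. To a normed local system $H$ on $Y$ we attach the sheaf $\mathcal H$ on $Y\times\R$ with stalks $(H_y)_{<t}$. We use the microsupport of \cite{ks} through the following estimate.
\begin{itemize}
\item[$(*)$] Suppose that a subsheaf of a constant sheaf lies locally between two constant subsheaves with finite quotient. Suppose that its stalks grow in the directions of an open convex cone. Then its microsupport lies, up to sign, in the polar cone.
\end{itemize}
Indeed, a composition series of the finite quotient reduces this to a constant sheaf extended by zero from an open set stable under the cone, which is \cite[Proposition 5.3.8]{ks}. By \eqref{slope}, the microsupport of $\mathcal W$ lies in the lines spanned by the covectors $dt-\re(\alpha'-\alpha)$. We also need a converse on curves.

\begin{lemma}\label{converse}
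Let $H$ be a normed local system on a disc. Let $\beta_1,\dots,\beta_m$ be holomorphic forms that are pairwise distinct at every point. If the microsupport of $\mathcal H$ lies in the lines spanned by the $dt-\re\beta_i$, then $H$ is split near every point.
\end{lemma}

\begin{proof}
Write $\re\beta_i=dh_i$. We first show that $u=\nu(c)$ is subharmonic for each nonzero $c\in H$. Suppose that a smooth function $\varphi$ touches $u$ from above at $s_0$. Then $c$ is a section of $\mathcal H$ on $\{t>\varphi\}$ which does not extend to $(s_0,u(s_0))$. Hence $d\varphi=dh_i$ at $s_0$ for some $i$.

Suppose that $\Delta\varphi(s_0)<0$. After adding a small quadratic function, we may assume that the contact is strict and that $\psi=\varphi-h_i$ has nondegenerate Hessian at $s_0$, with negative trace. For a small linear function $\ell$, the function $u-\varphi-\ell$ has a maximum at a point $s_\ell$ near $s_0$. By the previous paragraph $d\psi(s_\ell)=-\ell$, and comparison with $s_0$ gives $\ell(s_\ell-s_0)\leq0$. The points $s_\ell$ fill a neighborhood of $s_0$, so the Hessian of $\psi$ is nonnegative. This is a contradiction. Thus $u$ is subharmonic.

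The same argument applies to a nonzero $\xi\in H^\vee$. Indeed, $\xi$ defines a section of $\mathcal Hom(\mathcal H,F/\varpi\mathcal O_F)$ with support $\{t\geq-\nu(\xi)\}$, and the derived $\mathcal Hom$ has the opposite microsupport \cite[Proposition 5.4.14]{ks}. So a function touching $\nu(\xi)$ from above has differential $-dh_i$ for some $i$ at the point of contact.

Let $\nu'$ be the energy minimizing norm on a smaller disc with the boundary values of $\nu$. Where $\nu'$ is split, with basis $(e_j)$, the norm of the identity map $(H,\nu')\to(H,\nu)$ is $\max_j(\nu(e_j)-\nu'(e_j))$, which is subharmonic. This function is locally Lipschitz, and the exceptional set has length zero, so it is subharmonic throughout. Hence $\nu\leq\nu'$. The dual argument gives $\nu\geq\nu'$. Thus $\nu$ is pluriharmonic, with spectral forms among the $\beta_i$. Since these are pairwise distinct, Lemma \ref{cluster} shows that $\nu$ is split.
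\end{proof}

\subsection{Spectral curves with rational periods}\label{s:spectral}
In this and the next two subsections, $S$ is an affine curve and the fibers of $f$ are curves of genus $g\geq1$. Let $\mathfrak B\to S$ be the total space of $\bigoplus_{j=1}^rf_*\omega_{X/S}^{\otimes j}$. A point $a\in\mathfrak B$ over $s$ is a spectral curve in $T^*X_s$. Let $C_a$ be the normalization of the underlying reduced curve, and let $\lambda_a$ be the tautological holomorphic form on $C_a$. Call an irreducible curve in $\mathfrak B$ \emph{special} if it dominates $S$ and $\re[\lambda_a]\in H^1(C_a,\Q)$ for all but finitely many of its points $a$.

\begin{proposition}\label{special}
The degrees over $S$ of the special curves are bounded.
\end{proposition}

We use the Ax--Schanuel theorem of Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite[Theorem A]{bcfn} in the following form. Let $P\to J$ be a principal $G$-bundle with a flat connection whose differential Galois group is the connected semisimple group $G$. Let $Q\subset P$ be an irreducible subvariety. If a component $U$ of the intersection of $Q$ with a horizontal leaf has Zariski dense image in $J$, then $\dim Q\geq\dim U+\dim G$.

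\begin{proof}
Otherwise, choose a minimal closed subset of $\mathfrak B$ containing special curves of unbounded degree. It is irreducible. The special curves meeting any dense open subset $I$ of it are Zariski dense and have unbounded degree. We may therefore shrink $I$ freely. Assume that $I$ is smooth over $S$, and that the $C_a$ form a smooth family with constant multiplicities. Their first cohomology is a variation of Hodge structure $\HH$, with the algebraic section $\lambda$ of $\HH^{1,0}$.

Let $v\neq0$ be tangent to a fiber of $I\to S$. It gives a first order deformation of $C_a\to T^*X_s$ that moves the image. Contracting with the symplectic form gives a nonzero holomorphic form on $C_a$,whose class is $\nabla_v\lambda$. Along a special curve $\re\lambda$ is flat, and so is $\lambda$, because it is holomorphic. Hence $\ker\nabla\lambda$ is a rank one foliation on $I$ transverse to the fibers, the special curves are leaves, and
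\begin{equation}\label{positive}
\nabla\lambda(TI)\subset\HH^{1,0}.
\end{equation}

By Bonnet \cite{bonnet}, after shrinking $I$ there is a morphism $I\to T$, constant on leaves, whose very general fiber is the Zariski closure of a leaf. We may assume that it is a smooth topological fibration with connected fibers. It suffices to show that these fibers are curves, for then the leaves have bounded degree. Let $G$ be the connected algebraic monodromy group of $\HH$ on a fiber. It is a semisimple $\Q$-group, and its Lie algebra $\g$ is a sub-Hodge structure of $\End\HH$ at every point \cite{andre}. As the fiber varies, $\g$ forms a local subsystem of $\End\HH$ on $I$.

Let $J$ be a very general fiber, replaced by a finite cover on which the algebraic monodromy group is $G$. Since the connection is regular, the frames of $\HH$ reduce to a principal $G$-bundle $P\to J$ with Galois group $G$. Let $\Phi:P\to\HH_{a}$ record the coordinates of $\lambda$ in a frame. It has a constant value $v$ on a horizontal lift of a Zariski dense leaf. Thus $\Phi^{-1}(v)$ has dense image in $J$, and its nonempty fibers over $J$ are cosets of the stabilizer of $v$. Ax--Schanuel gives
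$$\dim J+\dim G-\dim Gv\geq1+\dim G.$$
On a dense open subset of $J$ the flat coordinates of $\lambda$ lie in the orbit $Gv$, so $\nabla\lambda(TJ)\subset\g\lambda$. The left side has dimension $\dim J-1\geq\dim Gv$. Therefore
\begin{equation}\label{orbit}
\nabla\lambda(TJ)=\g\lambda
\end{equation}
there. By \eqref{positive} we have $\g\lambda\subset\HH^{1,0}$. This is a closed condition, so it holds on all of $I$.

It follows that $\g^{-1,1}\lambda=0$. The vectors of $\HH^{1,0}$ killed by $\g^{-1,1}$ form a $\g$-module, so the $G$-module $M$ generated by $\lambda$ lies in $\HH^{1,0}$. The polarization makes $G(\R)$ act unitarily on $M\oplus\bar M$. At a general point of a special curve, $\re\lambda$ generates a rational $G$-module inside $M\oplus\bar M$. A subgroup of finite index in the monodromy group preserves both a lattice and a positive definite form in this module, so $G$ acts trivially on it. Hence $\g\lambda=0$ at such points. These are Zariski dense, so $\g\lambda=0$ on $I$. Now \eqref{orbit} gives $\dim J=1$.
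\end{proof}

\subsection{Depth of congruences}\label{s:depth}
Assume that $f$ has disjoint sections $\sigma,\sigma'$. Let $V,V'$ be pluriharmonic local systems on $X$ with algebraic spectral varieties, and let $W=\Hom(V,V')$. Put $E=\sigma^*W$. Let $H$ be the local system on $S$ with stalks
$$H_s=H^1(X_s\setminus\sigma'(s),\sigma(s);W).$$
It has rank $2g\operatorname{rank}W$, and there is a connecting map $\delta:E\to H$. Let $\mathcal C$ be the complex obtained from the constant sheaf $\Z$ by extension by zero across $\sigma$ and derived direct image across $\sigma'$. For a sheaf $\mathcal F$ put $K(\mathcal F)=Rf_*(\mathcal F\otimes^L\mathcal C)$. This commutes with restriction to fibers. On a fiber there is a triangle
\begin{equation}\label{triangle}
\mathcal F_{\sigma'(s)}[-2]\to R\Gamma(X_s,\sigma(s);\mathcal F)\to K(\mathcal F),
\end{equation}
whose first map is given by the class of a point. In particular $K(W)=H[-1]$.

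\begin{proposition}\label{depth}
There is a norm on $H$ with the following properties.
\begin{enumerate}
\item $K(W_{<t})=H_{<t}[-1]$ for every $t$.
\item A vector $w\in E_s$ extends to a section of $W/W_{<t}$ on $X_s$ if and only if $\nu(\delta w)<t$.
\item Outside a finite subset of $S$, the norms of $E$ and $H$ are split. Locally they have splitting bases $(e_j)$ and $(e'_j)$ such that, for each $j$, either $\delta e_j=0$, or
$$\delta e_j=e_j',\qquad\nu(e_j')=\nu(e_j)-b_j$$
with a constant $b_j\geq0$. The multiset of the \emph{depths} $b_j$ does not depend on the point.
\end{enumerate}
\end{proposition}

\begin{proof}
Work first on a fiber. Clearly $H^0K(W_{<t})=0$. Lemma \ref{maximum}(1) gives $H^0K(W/W_{<t})=0$, so $H^1K(W_{<t})$ injects into $H_s$. For a fine triangulation there is a constructible sheaf of lattices between $W_{<t-1}$ and $W_{<t}$. So the maps $H^iK(W_{<t-1})\to H^iK(W_{<t})$ factor through finitely generated modules. By Poincar\'e duality and Lemma \ref{maximum}(2), we have $H^2K(W_{<t}/W_{<t-1})=0$. Since $W_{<t-1}=\varpi W_{<t}$, Nakayama's lemma gives $H^2K(W_{<t})=0$.

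The modules $H^1K(W_{<t})$ are therefore lattices exhausting $H_s$, and they define a norm. A local trivialization of $(X,\sigma,\sigma')$ shows that it is locally Lipschitz in $s$. This proves (1). By \eqref{triangle}, the group $H^1(X_s,\sigma(s);W/W_{<t})$ injects into $H^1K(W/W_{<t})=H_s/(H_s)_{<t}$. This gives (2), and shows that $\nu(\delta)\leq0$.

Let $\Sigma_W\subset T^*X$ be the variety of differences $\alpha'-\alpha$. Consider the covectors $\beta\in T_s^*S$ for which either $f^*\beta$ lies in $\Sigma_W$ at some point of $X_s$, or $\beta$ is the restriction of a point of $\Sigma_W$ to $\sigma$ or $\sigma'$. They form an algebraic subset of $T^*S$ that is proper, hence finite, over $S$. Outside a finite subset of $S$, it is locally a disjoint union of graphs of holomorphic forms. Now $K(\mathcal W)=\mathcal H[-1]$ is built by triangles from $Rf_*\mathcal W$ and the restrictions of $\mathcal W$ to the two sections. By $(*)$ and the estimate for proper direct images \cite[Proposition 5.4.4]{ks}, Lemma \ref{converse} applies to $H$ and to $E$. So both are split there.

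For $k\leq\operatorname{rank}\delta$, the function $\nu(\wedge^k\delta)$ is locally a maximum of harmonic functions, and it is at most $0$. A subharmonic function bounded above on an algebraic curve is constant. Thus the singular values of $\delta$ are constant.

Finally, write $\delta$ as a matrix in local splitting bases, and take an entry of largest norm at $s_0$. Its norm is a harmonic function bounded by the constant $\nu(\delta)$, with equality at $s_0$. So it equals $\nu(\delta)$ near $s_0$. The elementary operations which clear its row and column are then isometries at all nearby points. The remaining block again has constant singular values, and (3) follows by induction.
\end{proof}

\subsection{Counting reductions}\label{s:count}
We say that $V$ and $V'$ are \emph{congruent} on $X_s$ if, for some $\eta>0$, the sheaf $W/W_{<-\eta}$ has a section on $X_s$ that is locally represented by isometries.

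\begin{proposition}\label{count}
Fix $s$, a spectral curve in $T^*X_s$, and a multiset of depths. Consider the pluriharmonic local systems $V$ of rank $r$ such that:
\begin{itemize}
\item $\det V$ is trivial, with a trivializing section of norm $0$;
\item $V|_{X_s}$ is absolutely irreducible and has the given spectral curve;
\item Proposition \ref{depth}(3) holds at $s$ for $\End V$, with the given depths.
\end{itemize}
The number of their congruence classes on $X_s$ is bounded in terms of $g,r,q$.
\end{proposition}

\begin{proof}
Here ``bounded'' means bounded in terms of $g,r,q$. The discriminant of the reduced spectral curve is a nonzero pluricanonical form of bounded weight. So $|Z|$ and the orders of contact of the sheets are bounded. Let $\Xi$ be the set of pairs $(\alpha,c)$, counted with multiplicity, where $\alpha$ lies on the spectral curve over some $x\in X_s$ and $c\in\R/\Z$ belongs to the type of $V_\alpha$ at $x$. Near $x$ we can refine $V_\alpha$ to an orthogonal sum $\bigoplus_cV_{\alpha,c}$.

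\smallskip\noindent\emph{Step 1: there are boundedly many possibilities for $\Xi$.}
Let $C$ be the normalization of the reduced spectral curve. Along a path in $C$, the type of $V_\alpha$ is translated by $\re\int\lambda$. A loop must carry this multiset to itself, so
\begin{equation}\label{periods}
\text{the periods of $\re\lambda$ lie in $\tfrac1{r!}\Z$.}
\end{equation}
Fix a primitive $\theta:C\to\R/\frac1{r!}\Z$ of $\re\lambda$. Modulo $\frac1{r!}\Z$, the set $\Xi$ is a union of at most $r$ graphs $\theta+k_i$, each over a component of $C$. Let $\Lambda$ be the set of values $\theta(y)-\theta(y')\pm b$, where $y,y'\in C$ have the same image in $T^*X_s$ and $b$ is zero or a depth. Its size is bounded.

We claim that the indices $i$ cannot be divided into two nonempty groups with no difference $k_i-k_j$ between the groups lying in $\Lambda$. Granting this, all the differences range over a set of bounded size. The condition on $\det V$ then leaves boundedly many choices for $\Xi$.

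Suppose that there is such a division. It divides $\Xi$ into two disjoint closed subsets. The local projectors onto the $V_{\alpha,c}$ belonging to the first subset agree modulo sections of negative norm. They give a section $\Pi$ of $W/W_{<-\eta}$, where $W=\End V$ and $\eta$ is small. Let $t$ be the least value of $\nu(\delta w)$ among the $w\in E_s$ that agree with $\Pi$ modulo $(E_s)_{<0}$. Since $V|_{X_s}$ is absolutely irreducible, $t$ is finite. By Proposition \ref{depth}(3), the number $-t$ is a positive depth.

Take $\eta$ sufficiently small, and lift the class of $\Pi$ to a section of $W/W_{<t+\eta}$. Iterating $x\mapsto3x^2-2x^3$, we may assume that this section is locally represented by idempotents $\Pi_i$. Their differences form a cocycle in $\mathcal M=W_{<t+\eta}/W_{<t-\eta}$, whose class is nonzero by the choice of $t$. Since the $\Pi_i$ are idempotent, the cocycle lies in the summand
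$$\mathcal M'=\Pi\mathcal M(1-\Pi)\oplus(1-\Pi)\mathcal M\Pi.$$

On $X_s\times(-\infty,t+2\eta)$, consider the corresponding summand of the sheaf $W_{<\max(\tau,t-\eta)}/W_{<t-\eta}$, where $\tau$ is the second coordinate. It is locally a sum of pieces coming from $\Hom(V_{\alpha,c},V_{\alpha',c'})$, with the two pairs in different subsets of $\Xi$. If $\alpha=\alpha'$, then $c'-c\not\equiv t$ by the definition of $\Lambda$, and the piece is zero for small $\eta$. If $\alpha\neq\alpha'$, then norms on the piece decrease in some direction $v$ tangent to $X_s$. Applying $(*)$ with a cone about $(v,0)$, we see that $\pm d\tau$ is not in the microsupport. So the direct image on the $\tau$-line is locally constant. It vanishes for $\tau\leq t-\eta$, and hence $H^1(X_s,\mathcal M')=0$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 2: for fixed $\Xi$, there are boundedly many local isometry classes.}
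Off $Z$, the local isometry class is determined by $\Xi$. At $z\in Z$, identify the stalk isometrically with a fixed normed space. For $x$ near $z$, the function $\nu_x(v)-\nu_z(v)$ depends only on the leading term of $v$. There are at most $rq^r$ leading terms up to powers of $\varpi$. Each such function is continuous, and at every $x$ it equals one of the branches of $\re\int_z^x\lambda$. Distinct branches agree only along boundedly many arcs issuing from $z$. Hence there are boundedly many continuous choices.

\smallskip\noindent\emph{Step 3.}
Fix $V$, and let $\mathcal G$ be its sheaf of local isometries, modulo those which differ from the identity by a section of negative norm. Its stalks have order at most $q^{r^2}$. It is locally constant off $Z$, by the remark after Lemma \ref{cluster}. Each $V'$ that is locally isometric to $V$ defines a $\mathcal G$-torsor, and local systems with isomorphic torsors are congruent. Since $X_s$ has a triangulation of bounded size with $Z$ among its vertices, there are boundedly many torsors.
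\end{proof}

\subsection{Periods over local fields}\label{s:local}
We can now establish the local theorem.

\begin{localthm}
There is an integer $N(f,r,F)\geq1$ such that, if $\rho:\pi\to\GL_r(\bar\Q_p)$ is semisimple, has traces in $F$, and has finite $\Gamma$-orbit, then every $\gamma\in\Gamma$ satisfies $\gamma^{Np^e}\rho\simeq\rho$ for some $e\geq0$.
\end{localthm}

\begin{proof}
Here ``bounded'' means bounded in terms of $f,r,F$. We may replace $\gamma$ by a bounded power, and $F$ by the compositum of its extensions of bounded degree.

\smallskip\noindent\emph{Step 1: reductions.}
By the Lefschetz theorems for fundamental groups, after shrinking $S$ and taking general complete intersections, we may assume that $S$ is an affine curve and that the fibers are curves. We may assume that their genus is positive. After a finite base change there is a section, so $\pi_1(X)=\pi\rtimes\Gamma$. We may also assume that $\rho$ is defined over $F$ and absolutely irreducible, since it suffices to treat its summands.

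Suppose that $r=1$. The vectors of $H^1(X_s,\Q)$ with finite orbit are all fixed by one subgroup $\Gamma_0$ of finite index. Then $\Gamma_0\cdot\rho$ lies in a coset of $H^1(X_s,\mu(F))$, where $\mu(F)$ is the group of roots of unity in $F$. So the orbit is bounded.

In general, let $G$ be the Zariski closure of $\rho(\pi)$. The eigenvalues of elements of $\rho(\pi)$ lie in a fixed finite extension of $F$. So a bounded power of each element has eigenvalues generating a torsion-free group, and lies in $G^\circ$. Thus $G/G^\circ$ has bounded exponent and boundedly many generators. Its order is bounded by Zelmanov's solution of the restricted Burnside problem \cite{zelmanov}. Hence one characteristic subgroup $\pi'\subset\pi$ of finite index, independent of $\rho$, has connected monodromy. Only boundedly many irreducible representations share a given restriction to $\pi'$, since they occur in the induced representation. So we may replace $X$ by the cover defined by $\pi'\rtimes\Gamma$ and pass to irreducible summands again.

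Now twist by an $r$th root of $\det\rho$, whose orbit is bounded by the case $r=1$. We may then assume that $\det\rho=1$, that $\mu_r\subset F$, and that $\rho$ has image in $\mu_r\cdot G(F)$, dense modulo scalars, with $G$ connected and semisimple. After another base change, we may assume that $f$ has disjoint sections $\sigma,\sigma'$.

\smallskip\noindent\emph{Step 2: the spectral curve.}
Let $S'\to S$ be a finite \'etale Galois cover whose fundamental group fixes $\rho$. This group is free. Choose an intertwiner for each free generator, and scale it to have determinant one; we enlarge $F$ to contain the $r$th roots of its original elements. This extends $\rho$ to a local system $V$ on $X\times_SS'$ with trivial determinant. Its monodromy normalizes $G$, whose centralizer consists of scalars. After enlarging $S'$, the monodromy therefore lies in $\mu_r\cdot G(F)$. Give $V$ a norm as in Proposition \ref{exist}. The degree of $S'$ is not bounded, but it will not enter our estimates.

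The spectral curves of $V$ on the fibers define a morphism $S'\to\mathfrak B$. Its image $B$ is special, by \eqref{periods}. Remove finitely many points from $S$ so that $B$ is \'etale over $S$, and so that Proposition \ref{depth}(3) holds for all pairs of Galois translates of $V$. Lift $\gamma$ to the fundamental group of this smaller curve, and let $\tilde S$ be its universal cover. On $X\times_S\tilde S$, put $V_i=(\gamma^i)^*V$. There are finitely many of these up to isometry. By Proposition \ref{special}, after replacing $\gamma$ by a bounded power, all the $V_i$ have the same spectral curve on each fiber. Write $E_{ij}$ and $H_{ij}$ for the local systems attached to $\Hom(V_i,V_j)$ in Section \ref{s:depth}.

\smallskip\noindent\emph{Step 3: the reduction.}
For a split normed local system $H$ on $\tilde S$, let $\gr_t^0H$ be the sheaf of germs with $\nu\leq t$ near the point, modulo those with $\nu<t$ at the point. It is a local system of vector spaces over the residue field. By the maximum principle, only basis vectors with constant exponent contribute to it. Choose $s\in\tilde S$ such that no nonconstant exponent of any $E_{ij}$ or $H_{ij}$ takes, at $s$, a value congruent modulo $\Z$ to zero or to the negative of a depth. This excludes only countably many analytic arcs. At those levels $t$, the stalk of $\gr_t^0$ at $s$ is all of $\gr_t$.

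The $\End V_i$ have the same depths, by Proposition \ref{depth}(3). By Proposition \ref{count}, there are $i<j$, both bounded, such that $V_i$ and $V_j$ are congruent on $X_s$. The value of the congruence at $\sigma(s)$ lies in the kernel of $\delta:\gr_0^0E_{ij}\to\gr_0^0H_{ij}$. So it extends to a flat section of this kernel on $\tilde S$, as does its inverse. Translate by $\gamma^{-i}$ and replace $\gamma$ by $\gamma^{j-i}$. We obtain an invertible flat section $u_1$ of this kernel for the pair $(V_0,V_1)$. Put
$$u_0=1,\qquad u_{i+1}=\gamma^*u_i\circ u_1,\qquad u_{ij}=u_ju_i^{-1}.$$

By Proposition \ref{depth}(2) and Lemma \ref{maximum}(1), near any fiber $u_{ij}$ extends to a section $\phi$ of $W/W_{<-3\eta}$ with $\nu(\phi)\leq0$, for some $\eta>0$. Here $W=\Hom(V_i,V_j)$. Composition with $\phi$ acts on the sheaves $\Hom(V_k,V_i)_{<t'}/\Hom(V_k,V_i)_{<t-\eta}$ for $t-\eta\leq t'\leq t+\eta$, and similarly on the other side. By Proposition \ref{depth}(1), it therefore acts on $\gr_t^0H$. This action depends only on $u_{ij}$. In this way we identify the global sections of $\gr_t^0H_{ij}$ with
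$$M_t=H^0(\tilde S,\gr_t^0H_{00}),$$
by $x\mapsto u_j^{-1}xu_i$. Under these identifications, $\gamma^*$ becomes the linear automorphism $T(x)=u_1^{-1}(\gamma^*x)u_1$ of $M_t$. Since $\dim M_t\leq2gr^2$ for every $t$, a single bounded power of $T$ is the identity for all $t$. Replacing $\gamma$ and $u_1$ accordingly, we may assume that $T=1$.

\smallskip\noindent\emph{Step 4: the deeper levels.}
For $m\geq1$, let $t(m)<0$ be the least value of $\nu(\delta w)$ as $w\in(E_{0m})_s$ ranges over the lifts of $u_{0m}$. By Proposition \ref{depth}(3), it is either $-\infty$ or the negative of a depth. So it takes finitely many values. If $t(m)=-\infty$, then $V_0\simeq V_m$ on $X_s$. It therefore suffices to prove that $t(pm)<t(m)$ whenever $t=t(m)$ is finite.

For a lift $w$ of $u_{ij}$ at $s$ with $\nu(\delta w)\leq t$, let $o(w)\in M_t$ be the class of $\delta w$. Let $O_{ij}\subset M_t$ be the set of these classes. In the bases of Proposition \ref{depth}(3), this set is described by conditions on the coefficients of the basis vectors with constant exponent only. The description is locally constant on $\tilde S$. Hence
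$$O_{i+1,j+1}=T(O_{ij})=O_{ij}.$$

Next let $w,w'$ be such lifts of $u_{ij},u_{jk}$. For small $\eta$, they extend to sections modulo norm $<t+\eta$ on $X_s$. Choose local representatives $\phi_a,\phi'_a$, equal to $w,w'$ at $\sigma(s)$. They have norm $0$ by Lemma \ref{maximum}(1). Up to a common sign, $\delta w$ and $\delta w'$ are represented by the cocycles $\phi_a-\phi_b$ and $\phi'_a-\phi'_b$. The identity
$$\phi'_a\phi_a-\phi'_b\phi_b=(\phi'_a-\phi'_b)\phi_a+\phi'_b(\phi_a-\phi_b)$$
shows that $\nu(\delta(w'w))\leq t$ and $o(w'w)=o(w')+o(w)$.

Choose $o\in O_{0m}$. For $0\leq i<p$, choose a lift $w_i$ of $u_{im,(i+1)m}$ with $o(w_i)=o$. Their composite $w$ lifts $u_{0,pm}$, and $o(w)=p\,o=0$. Thus $\nu(\delta w)<t$, as required.
\end{proof}

\subsection{Orbits over number fields}\label{s:global}
It remains to combine two primes.

\begin{globalthm}
There is a constant $C(f,r,D)$ such that every semisimple $\rho:\pi\to\GL_r(\C)$ with finite $\Gamma$-orbit and with traces in a number field of degree at most $D$ satisfies $|\Gamma\cdot\rho|\leq C(f,r,D)$.
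\end{globalthm}

\begin{proof}
For $p=2,3$, let $F_p$ be the compositum of the extensions of $\Q_p$ of degree at most $D$, and put $N_p=N(f,r,F_p)$. The representation $\rho$ is defined over $\bar\Q$, and any embedding of $\bar\Q$ into $\bar\Q_p$ carries its traces into $F_p$. By Theorem \ref{local}, the period of $\rho$ under any $\gamma\in\Gamma$ divides both $N_22^e$ and $N_33^e$ for large $e$. Hence it divides $N_2N_3$. The same holds for every point of the orbit.

So $\Gamma$ acts on the orbit through a finite group of exponent dividing $N_2N_3$. Since $\Gamma$ is finitely generated, Zelmanov's theorem \cite{zelmanov} bounds the order of this group independently of $\rho$.
\end{proof}

Theorem \ref{mcg} follows by applying this to the universal curve over the moduli space of curves of genus $g$ with level $3$ structure, whose fundamental group has finite index in the mapping class group.

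\begin{thebibliography}{99}
\bibitem{andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem{bl} H.~Bass and A.~Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. 44 (1983).
\bibitem{bgmw} I.~Biswas, S.~Gupta, M.~Mj, and J.~P.~Whang, \emph{Surface group representations in $\SL_2(\C)$ with finite mapping class orbits}, Geom. Topol. 26 (2022).
\bibitem{bcfn} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem{bonnet} P.~Bonnet, \emph{Minimal invariant varieties and first integrals for algebraic foliations}, Bull. Braz. Math. Soc. 37 (2006).
\bibitem{bdm} C.~Breiner, B.~K.~Dees, and C.~Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, arXiv:2408.02783.
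\bibitem{bddm} D.~Brotbek, G.~Daskalopoulos, Y.~Deng, and C.~Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.
\bibitem{cs} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).
\bibitem{fakhruddin} N.~Fakhruddin, \emph{Boundedness results for periodic points on algebraic varieties}, Proc. Indian Acad. Sci. Math. Sci. 111 (2001).
\bibitem{gmn} D.~Gaiotto, G.~Moore, and A.~Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem{gs} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.
\bibitem{ks} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{knps} L.~Katzarkov, A.~Noll, P.~Pandit, and C.~Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
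\bibitem{kuwagaki} T.~Kuwagaki, \emph{On the generic existence of WKB spectral networks/Stokes graphs}, arXiv:2408.05399.
\bibitem{ll} A.~Landesman and D.~Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).
\bibitem{landvogt} E.~Landvogt, \emph{Some functorial properties of the Bruhat--Tits building}, J. Reine Angew. Math. 518 (2000).
\bibitem{litt} D.~Litt, \emph{Motives, mapping class groups, and monodromy}, arXiv:2409.02234.
\bibitem{ms} P.~Morton and J.~H.~Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), 97--110.
\bibitem{tamarkin} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
\bibitem{whang} J.~P.~Whang, \emph{On periodic orbits of polynomial maps}, arXiv preprint, 2023.
\bibitem{zelmanov} E.~Zelmanov, \emph{Solution of the restricted Burnside problem for groups of odd exponent}, Math. USSR-Izv. 36 (1991); \emph{Solution of the restricted Burnside problem for $2$-groups}, Math. USSR-Sb. 72 (1992).
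\end{thebibliography}

\end{document}
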